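\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\newenvironment{pfclaim}{\par\noindent\textsc{Proof of Claim.}}{\hfill$\blacktriangleleft$\par\medskip}

\newcommand{\PDL}{\ensuremath{\mathrm{PDL}}}
\newcommand{\GPDL}{\ensuremath{\mathrm{gPDL}}}
\newcommand{\WCL}{\ensuremath{\mathrm{WCL}}}
\newcommand{\MSO}{\ensuremath{\mathrm{MSO}}}
\newcommand{\muML}{\ensuremath{\mu\mathrm{ML}}}
\newcommand{\props}{\mathsf{P}}
\newcommand{\acts}{\mathsf{D}}
\newcommand{\aA}{\mathbb{A}}
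\newcommand{\aB}{\mathbb{B}}
\newcommand{\tT}{\mathbb{T}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\nada}{\varnothing}

\title{Definability in PDL and in weak chain logic is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that it is decidable whether a formula of the modal $\mu$-calculus is equivalent to a formula of Propositional Dynamic Logic (\PDL). This is the first of three results.
\begin{enumerate}[(1)]
\itemsep 0pt
\item \textit{Definability in \PDL}: there is an algorithm which decides if a given $\mu$-calculus formula has a \PDL{} equivalent, and finds one if it does.
\item \textit{Definability in weak chain logic}: the same holds for \MSO{} and weak chain logic (\WCL), on the class of all trees and on the infinite binary tree.
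\item \textit{Automata and games}: a regular tree language is definable in \WCL{} exactly when it and its complement are recognized by automata whose only acceptance condition is the existence of finite paths. We characterize this property by a game.
\end{enumerate}
The first result answers a question that Carreiro's work on \PDL{} and \WCL{} leaves as a major open problem.

\bigskip\noindent
\textbf{Keywords:} Propositional Dynamic Logic, modal $\mu$-calculus, weak chain logic, definability problem, interpolation, parity automata, boundedness.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This article is about recognizing the properties of transition systems that can be written in Propositional Dynamic Logic~\cite{FL79}. Every formula of \PDL{} can be translated to the modal $\mu$-calculus (\muML). The converse fails, since iteration in \PDL{} follows one finite path at a time, while a fixpoint may branch or run forever. We give an algorithm that tells which formulas of \muML{} can be translated back.

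\paragraph{Definability in \PDL.}
The position of \PDL{} inside \muML{} has been described in two ways. The second uses weak chain logic (\WCL), the variant of monadic second-order logic (\MSO) whose quantifiers range over subsets of finite paths.

\begin{fact}[\cite{CV14,Car15a,Car15b}]
\PDL{} has the expressive power of the fragment of \muML{} in which fixpoints are applied only to completely additive formulas. It also has the expressive power of the bisimulation-invariant fragment of \WCL.
\end{fact}

Neither description provides a test, because a formula outside these fragments may be equivalent to one inside. Carreiro~\cite[Section~8]{Car15a} calls the existence of such a test a major open problem. Our main result solves it.

\begin{theorem}\label{thm:pdl}
It is decidable whether a given formula of \muML{} is equivalent, over all transition systems, to a formula of \PDL. If it is, such a formula can be computed. The same holds for equivalence over finite transition systems.
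\end{theorem}

The theorem applies to every logic with an effective translation into \muML, such as CTL$^*$, game logic and \PDL{} with the repeat operator.

Definability was known to be decidable for basic modal logic~\cite{Ott99,JK25} and for the first level of the alternation hierarchy~\cite{KW02}. There are also results for the second level and for weak \MSO, provided that the input is of B\"uchi type~\cite{CKLV13,SW16,LQ17}. For \PDL{} we know of no earlier decision procedure, even for alternation-free input.

\paragraph{Definability in weak chain logic.}
We obtain Theorem~\ref{thm:pdl} from a statement that does not assume bisimulation invariance. Trees may be finite or infinite, and of any branching degree.

\begin{theorem}\label{thm:wcl}
It is decidable whether a given formula of \MSO{} is equivalent on trees to a formula of \WCL. If it is, such a formula can be computed. The same holds on labellings of the infinite binary tree.
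\end{theorem}

The corresponding question for the class of \emph{finite} trees is the definability problem for Thomas' chain logic~\cite{Tho84,Boj04,BM17}. It was suggested in~\cite{Car15a} as a route to Theorem~\ref{thm:pdl}. We do not take this route, and our proof makes essential use of infinite trees.

\paragraph{Automata and games.}
An \emph{eventuality automaton} is a non-deterministic tree automaton whose states carry obligations, each of which has to be discharged along a finite path. With every parity automaton $\aA$ we also associate a \emph{path game}, which defines approximations
\[
L_1(\aA)\supseteq L_2(\aA)\supseteq\dots\supseteq L(\aA).
\]
In this game the automaton player never has to show a whole run. She only has to continue a run along the finite paths that her opponent names.

\begin{theorem}\label{thm:char}
Let $\aA$ and $\aA'$ be non-deterministic parity automata for a tree language $L$ and for its complement. The following are equivalent:
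\begin{enumerate}[(i)]
\itemsep 0pt
\item $L$ is definable in \WCL,
\item $L$ is definable in \PDL{} with graded modalities,
\item $L$ and its complement are recognized by eventuality automata,
\item $L_N(\aA)=L(\aA)$ and $L_N(\aA')=L(\aA')$ for some $N$.
\end{enumerate}
\end{theorem}

The three equivalences are proved in Sections~\ref{sec:gpdl}, \ref{sec:ev} and~\ref{sec:game}. The passage to (iii) removes the nesting of negations from the problem, and leaves two independent conditions, one for each side. The passage to (iv) replaces the search for an automaton by the search for a number. Sections~\ref{sec:memory} and~\ref{sec:decide} show how to decide whether this number exists.

\section{Preliminaries}

\subsection{Transition systems, trees and paths}

Let $\props$ be a finite set of proposition letters and $\acts$ a finite non-empty set of actions. Subsets of $\props$ are called \emph{colors}. A transition system is a pointed Kripke model over $\props$ and $\acts$. It is a \emph{tree} if every node is reached from the root by exactly one sequence of labelled edges. These are the strict trees of~\cite{Car15a}. We write $\kappa(v)$ for the color of a node $v$, and we speak of its $\ell$-children for $\ell\in\acts$. The $\omega$-unravelling $\mS^\omega$ of a system $\mS$ is the tree, bisimilar to $\mS$, obtained by unravelling with $\omega$ copies of every edge.

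A \emph{tree language} is a class of trees. A \emph{projection} of a language is obtained by erasing some proposition letters from all its trees.

A \emph{path} is a finite sequence $v_0,\dots,v_n$, with $n\geq0$, in which each node is a child of the previous one. Its \emph{frontier} consists of the children of its nodes that are not themselves on the path. To count a set \emph{up to $k$} is to take the minimum of $k$ and its cardinality.

\subsection{The logics}

The formulas and programs of \emph{graded} \PDL{} (\GPDL) are given by
\begin{align*}
\varphi&::=\top\mid p\mid\lnot\varphi\mid\varphi\lor\varphi\mid\dia{\pi}\varphi\mid\dia{\ell}^{\geq k}\varphi,\\
\pi&::=\ell\mid\pi;\pi\mid\pi\cup\pi\mid\pi^*\mid\varphi?,
\end{align*}
where $p\in\props$, $\ell\in\acts$ and $k\geq1$. The formula $\dia{\ell}^{\geq k}\varphi$ says that at least $k$ $\ell$-successors satisfy $\varphi$. The other constructs have their usual meaning, and they make up \PDL. We write $\acts$ also for the union of all actions. For a finite set $\Phi$ of formulas, the \emph{$\Phi$-type} of a node is the set of members of $\Phi$ that hold there. The $\Phi$-type of a tree is that of its root.

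The formulas of \WCL{} are given by
\[
\varphi::={\Downarrow}p\mid p\sqsubseteq q\mid R_\ell(p,q)\mid\lnot\varphi\mid\varphi\lor\varphi\mid\exists p.\varphi .
\]
The atoms say that $p$ holds exactly at the root, that every $p$-node is a $q$-node, and that every $p$-node has an $\ell$-child satisfying $q$. The quantifier ranges over \emph{finite chains}, that is, over subsets of paths. Individual variables can be simulated by singletons. In \MSO{} the quantifier ranges over all sets. Formulas of \muML{} are bisimulation-invariant and translate effectively to \MSO.

\subsection{Parity automata and games}

A \emph{transition map} on a finite set $Q$, with \emph{threshold} $k\geq1$, assigns to every state $q$ and color $c$ a set $\Delta(q,c)$ of functions $\acts\times Q\to\{0,\dots,k\}$. A labelling $\rho$ of nodes by states is \emph{correct at $v$} if $\Delta(\rho(v),\kappa(v))$ contains the function that counts, up to $k$, the children of $v$ with each action and state. A \emph{run} labels a whole tree and is correct everywhere. A \emph{partial run} along a path labels the path and its frontier, and is correct at the nodes of the path.

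An infinite sequence of priorities satisfies the \emph{parity condition} if the \emph{largest} priority that occurs infinitely often is even. A (non-deterministic) \emph{parity automaton} $\aA=(A,\Delta,\Omega,a_I)$ has a transition map on $A$, an initial state $a_I$ and priorities $\Omega:A\to\{1,\dots,d\}$. We keep the priority $0$ for later use. The language $L(\aA)$ consists of the trees that have a run from $a_I$ satisfying the parity condition on every infinite branch.

\begin{fact}[\cite{Wal02}]\label{fact:mso}
Every formula of \MSO{} can be effectively translated to a parity automaton that is equivalent on trees. Equivalence of \MSO{} formulas on trees is decidable.
\end{fact}

In~\cite{Wal02} the transitions are sentences of monadic first-order logic with equality, which amount to counting up to a threshold. Actions are accommodated by treating the action of an edge as a label of its target, and recording it in the state.

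Games are played by $\exists$ (she) and $\forall$ (he).

\begin{fact}[\cite{BL69,EJ91}]\label{fact:games}
In a game on a finite graph with an $\omega$-regular winning condition, one of the players has a finite-memory winning strategy, and it is decidable which one. In a parity game, each player has a positional strategy that wins from all of his or her winning positions.
\end{fact}

\section{Graded PDL and weak chain logic}\label{sec:gpdl}

In this section we show that \GPDL{} can express the existence of a path with any regular property. As a first application we prove that it is equivalent to \WCL{} on trees.

\subsection{Regular properties of paths}

\begin{definition}
Let $\Phi$ be a finite set of \GPDL{} formulas and let $K\geq1$. The \emph{$(\Phi,K)$-description} of a path $v_0,\dots,v_n$ is the word whose $i$-th letter records
\begin{itemize}
\itemsep 0pt
\item the color of $v_i$,
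\item the action that leads to $v_{i+1}$, or an end marker if $i=n$,
\item the number, up to $K$, of frontier children of $v_i$ with each action and $\Phi$-type.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:path}
For every regular language $R$ there is a \GPDL{} formula that holds at a node $v$ iff some path from $v$ has its $(\Phi,K)$-description in $R$.
\end{lemma}
\begin{proof}
We may assume that the words of $R$ have an end marker in their last letter and nowhere else. A letter with an end marker is expressed by a test. A letter with action $\ell$ is expressed by a finite union of programs $\alpha?;\ell;\beta?$. Here $\beta$ fixes the $\Phi$-type of the next node, and $\alpha$ fixes the current color and the number, up to $K+1$, of all children with each action and $\Phi$-type. Substitute these programs into a regular expression for $R$. If $\pi$ is the result, then $\dia{\pi}\top$ is the required formula.
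\end{proof}

The next lemma allows a word automaton that reads a description to guess a partial run.

\begin{lemma}\label{lem:local}
Consider a transition map on $Q$ with threshold $k$, let $K=k|Q|$, and suppose that every $\Phi$-type comes with a set of permitted states. Put a state $q$ at $v_i$ and, if $i<n$, a state $q'$ at $v_{i+1}$. Whether the frontier children of $v_i$ can be given permitted states that make the labelling correct at $v_i$ depends only on $q$, $q'$ and the $i$-th letter of the $(\Phi,K)$-description.
\end{lemma}
\begin{proof}
Treat the frontier children of each action and $\Phi$-type separately. It is enough to see that, if two sets have at least $K$ elements, then every map from the first to $Q$ can be imitated on the second with the same fibre sizes up to $k$. These truncated sizes add up to at most $K$, and some fibre has at least $k$ elements. So we can copy the truncated sizes and put all remaining elements in that fibre.
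\end{proof}

\subsection{Equivalence of gPDL and WCL, on trees}

\begin{proposition}\label{prop:wcl}
\GPDL{} and \WCL{} define the same tree languages.
\end{proposition}
\begin{proof}
\fbox{$\subseteq$} Graded modalities are first-order. To express $\dia{\pi}\varphi$, take a word automaton for $\pi$ over the alphabet of actions and tests. Quantify over a path, and over the subsets of this path on which a run of the word automaton enters a node in each state. All these sets are finite chains.

\medskip\noindent
\fbox{$\supseteq$} Add to \WCL{} the atoms `$p$ holds at the root' and `$p$ is empty'. The \emph{$n$-theory} of a tree is the set of formulas of quantifier rank at most $n$ that it satisfies. For a fixed set of letters there are finitely many $n$-theories. If a new letter is interpreted as the empty set, then the old $n$-theory determines the new one.

\begin{claim}
The $n$-theory of a tree is determined by the color of the root and the number, up to $n+1$, of children of the root with each action and each $n$-theory of their subtree.
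\end{claim}
\begin{pfclaim}
For $n=0$ this follows by inspecting the atoms. Let two trees agree on these data for $n+1$, and mark a finite chain in the first. Mark the root of the second tree iff the root of the first is marked. The chain meets the subtree of at most one child $u$. If there is such a child, choose a child $u'$ in the second tree with the same action and $(n+1)$-theory. Mark a finite chain in its subtree so that the two marked subtrees have the same $n$-theory. For the other children the numbers still agree up to $n+1$. By induction, the marked trees have the same $n$-theory.
\end{pfclaim}

We now show by induction on $n$ that every $n$-theory is definable in \GPDL. The atoms are easy: for example, $R_\ell(p,q)$ is $[\acts^*](p\to\dia{\ell}q)$. Consider $\exists p.\psi$ with $\psi$ of rank $n$, and let $\Phi$ define the $n$-theories without $p$. A finite chain lies on a path from the root, and it does not meet the subtrees at the frontier of this path. By the Claim, a word automaton can read the $(\Phi,n+1)$-description backwards, guess the chain, and compute the $n$-theory of the marked tree. Lemma~\ref{lem:path} then gives a formula for $\exists p.\psi$.
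\end{proof}

\paragraph{Historical remarks and related results.}
This is a standard use of the composition method. Similar correspondences for chain and path logics appear in~\cite{Tho87,MR03,Boj04}. A connection between graded \PDL{} and the automata for \WCL{} is conjectured in~\cite[Section~8]{Car15a}.

\section{Eventuality automata}\label{sec:ev}

In this section we prove that a language is definable in \GPDL{} iff it and its complement are recognized by automata of the following kind.

\begin{definition}
An \emph{eventuality automaton} $\aB$ consists of
\begin{itemize}
\itemsep 0pt
\item a finite set $B$ of states, a set $I\subseteq B$ of initial states and a transition map on $B$,
\item a finite non-empty set $E(b)$ of \emph{eventualities} for each state $b$,
\item relations $\to_\ell$, for $\ell\in\acts$, between the pairs $(b,e)$ with $e\in E(b)$, and a set of \emph{final} pairs.
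\end{itemize}
Given a labelling $\rho$ by states, a \emph{thread} is a sequence $(v_0,e_0),\dots,(v_n,e_n)$ along a path such that $e_i\in E(\rho(v_i))$ and $(\rho(v_i),e_i)\to_\ell(\rho(v_{i+1}),e_{i+1})$, where $\ell$ is the action between the two nodes. The thread is \emph{complete} if $(\rho(v_n),e_n)$ is final. We impose the following condition on $\aB$.
\begin{description}
\item[(progress)] If $\rho$ is correct at $v$, then every incomplete thread that ends at $v$ can be extended to a child of $v$.
\end{description}
A run $\rho$ is \emph{accepting} if every pair $(v,e)$ with $e\in E(\rho(v))$ starts a complete thread. We write $L(\aB,b)$ for the class of trees with an accepting run from $b$, and $L(\aB):=\bigcup_{b\in I}L(\aB,b)$.
\end{definition}

The restriction of an accepting run to a subtree is accepting. The languages of these automata are closed under projection, by taking the union of $\Delta(b,c)$ over all values of the erased letters. The \emph{product} of two automata has pairs as states, requires correctness in both components, and takes the disjoint union of their eventualities. Its accepting runs are the pairs of accepting runs.

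\subsection{From gPDL to eventuality automata}

\begin{proposition}\label{prop:toaut}
Every language definable in \GPDL{} is recognized by an eventuality automaton.
\end{proposition}
\begin{proof}
Fix a formula $\varphi$. For every subformula $\dia{\pi}\chi$, including those inside tests, take a word automaton without empty transitions for $\pi;\chi?$, over the alphabet of actions and tests. For each of its states $r$ let $e_r:=\dia{\pi_r}\top$, where $\pi_r$ is a regular expression for the words accepted from $r$. If $r$ is the initial state, then $e_r$ is equivalent to $\dia{\pi}\chi$. Let $\Sigma$ consist of $\props$, the subformulas of $\varphi$ and all the $e_r$. Let $k\geq1$ bound the grades in $\varphi$.

The states are the $\Sigma$-types realized in trees, and the initial ones are those containing $\varphi$. A function belongs to $\Delta(b,c)$ if it counts, up to $k$, the children of each action and $\Sigma$-type of some node that has type $b$ and color $c$. The set $E(b)$ consists of the formulas $e_r\in b$, together with a dummy eventuality that is always final. The pair $(b,e_r)$ is final if tests belonging to $b$ lead from $r$ to an accepting state. We put $(b,e_r)\to_\ell(b',e_{r'})$ if tests belonging to $b$, followed by $\ell$, lead from $r$ to $r'$. Progress holds because every transition is realized in a tree. Labelling the nodes of a tree by their types gives an accepting run.

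Conversely, let $\rho$ be an accepting run. We show by induction that a subformula holds at $v$ iff it belongs to $\rho(v)$. For letters, Booleans and graded modalities, this follows because the transition at $v$ is realized. If $\dia{\pi}\chi\in\rho(v)$, then a complete thread witnesses it, since by induction the tests along the thread are true.

Suppose that $\dia{\pi}\chi$ holds at $v$. Take a witnessing path $v_0,\dots,v_n$, and let $r_i$ be the state in which the word automaton enters $v_i$. By induction, the tests used at $v_i$ belong to $\rho(v_i)$. As $\rho(v_n)$ is a realized type, it contains $e_{r_n}$. If $e_{r_{i+1}}\in\rho(v_{i+1})$, then $e_{r_i}\in\rho(v_i)$, because the transition at $v_i$ is realized. Hence $e_{r_0}\in\rho(v)$, and so $\dia{\pi}\chi\in\rho(v)$.
\end{proof}

\subsection{Assembling runs}

A \emph{fragment} for $\aB$ is a path together with its frontier and a partial run. The colors of the frontier nodes are left unspecified. The fragment \emph{settles} an eventuality $e$ of its first state if a complete thread from the first node and $e$ lies within the path. A fragment can be attached to a frontier node of another one if the states match.

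\begin{lemma}\label{lem:glue}
Let $U\subseteq B$. Suppose that for all $b\in U$ and $e\in E(b)$ we are given a fragment $F(b,e)$ that starts in $b$, settles $e$, and has all its frontier states in $U$. Then for every $b\in U$ there is a tree with an accepting run from $b$ that is assembled from these fragments.
\end{lemma}
\begin{proof}
We build the tree from the root. Call the root and the frontier nodes of the attached fragments \emph{junctions}. Every junction $v$ receives a linear order on $E(\rho(v))$, which is arbitrary at the root. At $v$ we attach $F(\rho(v),e)$, where $e$ is the least eventuality.

By progress, every eventuality on the path of this fragment starts a thread that is complete or ends at the frontier. Fix such a thread for each eventuality at $v$ other than $e$. At a frontier node $u$, list first the eventualities in which these threads end, ordered by their least origin at $v$, and then list the others.

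The first eventuality at a junction starts a complete thread. For $i>1$, the $i$-th one starts a thread that is complete or leads to one of the first $i-1$ eventualities at a later junction. By induction on $i$, all eventualities at junctions start complete threads. The same then holds at the other nodes.
\end{proof}

\subsection{Separation theorem}

\begin{theorem}\label{thm:sep}
If $\aB_1$ and $\aB_2$ are eventuality automata with disjoint languages, then some \GPDL{} formula is true on $L(\aB_1)$ and false on $L(\aB_2)$.
\end{theorem}
\begin{proof}
Call a pair of states $(b_1,b_2)$ \emph{linked} if no \GPDL{} formula is true on $L(\aB_1,b_1)$ and false on $L(\aB_2,b_2)$. For every other pair choose such a formula $\theta_{b_1,b_2}$, and let $\Phi$ be the set of chosen formulas.

\begin{claim}
For every linked pair and each of its eventualities $e$ in the product automaton, there is a fragment of the product that starts in this pair, settles $e$, and has only linked pairs on its frontier.
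\end{claim}
\begin{pfclaim}
Let the pair be $(b_1,b_2)$. As \GPDL{} is closed under negation, we may assume by symmetry that $e$ belongs to $b_1$. Permit a state $b$ of $\aB_1$ for a $\Phi$-type if some tree in $L(\aB_1,b)$ has this type. Let $\Theta$ be the class of trees in which some path from the root carries a partial run of $\aB_1$ that starts in $b_1$, settles $e$, and has permitted states on the frontier.

By Lemma~\ref{lem:local}, a word automaton can recognize the descriptions of these paths, guessing the states on the path and the thread. So $\Theta$ is definable in \GPDL, by Lemma~\ref{lem:path}. Also $L(\aB_1,b_1)\subseteq\Theta$, as we see by restricting an accepting run to the path of a complete thread for $e$ and its frontier. Since the pair is linked, $\Theta$ contains a tree of $L(\aB_2,b_2)$.

In this tree, pair the partial run of $\aB_1$ with an accepting run of $\aB_2$ from $b_2$. The result is a fragment of the product that settles $e$. Let $u$ be a frontier node, labelled $(b,b')$. The subtree at $u$ belongs to $L(\aB_2,b')$ and has the $\Phi$-type of a tree in $L(\aB_1,b)$. No member of $\Phi$ separates these two languages, so $(b,b')$ is linked.
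\end{pfclaim}

By Lemma~\ref{lem:glue}, the two languages of a linked pair intersect. Hence no pair of initial states is linked, and $\bigvee_{b_1\in I_1}\bigwedge_{b_2\in I_2}\theta_{b_1,b_2}$ is the required formula.
\end{proof}

\paragraph{Historical remarks and related results.}
Proposition~\ref{prop:toaut} and Lemma~\ref{lem:glue} adapt the usual model constructions for \PDL~\cite{FL79,Pra79}. Theorem~\ref{thm:sep} is an analogue of Rabin's theorem that disjoint B\"uchi languages are separated in weak \MSO~\cite{Rab70}. It is also a graded form of Craig interpolation with respect to proposition letters. Interpolation for \PDL{} itself was proved with cyclic tableaux by Borzechowski, Gattinger, Hansen, Ramanayake, Trucco Dalmas and Venema~\cite{BGH26}.

\section{The path game}\label{sec:game}

We now characterize the languages that an eventuality automaton can separate from the language of a given parity automaton. We use a finite substitute for the parity condition.

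\begin{definition}
Let $N\geq1$. An \emph{$N$-burst} in a sequence of priorities is a finite contiguous segment whose largest priority is even, positive, and occurs at least $N$ times.
\end{definition}

Let $\aA=(A,\Delta,\Omega,a_I)$ be a parity automaton and let $\rho$ be a partial run along $v_0,\dots,v_n$. Each frontier child $u$ of a node $v_i$ gives an \emph{outcome} $(j,u,\rho(u))$ of $\rho$, where $j$ is the largest of the priorities $\Omega(\rho(v_0)),\dots,\Omega(\rho(v_i))$.

\begin{definition}
The \emph{path game} of $\aA$ on a tree is played in rounds. From a position $(v,a)$,
\begin{enumerate}[1.]
\itemsep 0pt
\item $\forall$ chooses a path from $v$,
\item $\exists$ chooses a partial run along this path that starts in $a$,
\item $\forall$ chooses an outcome $(j,u,a')$. The round has priority $j$, and the next position is $(u,a')$.
\end{enumerate}
Player $\exists$ \emph{wins at level $N$} as soon as $\forall$ is stuck or the priorities of the rounds contain an $N$-burst. She loses all other matches. We write $L_N(\aA)$ for the class of trees on which she has a winning strategy at level $N$ from the root and $a_I$.
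\end{definition}

By following an accepting run, $\exists$ wins at every level. So $L(\aA)\subseteq L_{N+1}(\aA)\subseteq L_N(\aA)$.

\begin{remark}
Let $\aA$ check for an infinite branch by sending a state $a$ to one child and an always accepting state to the others. Give both states priority $2$. On the complete binary tree of depth $N$, player $\exists$ survives $N$ rounds by sending $a$ to a child that is off the chosen path. Hence $L_N(\aA)\neq L(\aA)$ for all $N$. By the next theorem, no eventuality automaton recognizes the well-founded trees.
\end{remark}

We need a fixpoint description of the winning positions. Take a deterministic word automaton, with initial state $m_0$, that reads priorities and enters an absorbing state $\top$ exactly when an $N$-burst has appeared. Write $m\cdot j$ for its transitions. Let $\mathit{Win}$ be the least set of triples that contains all $(v,a,\top)$, and contains $(v,a,m)$ whenever
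\begin{equation}\label{eq:win}
\begin{array}{c}
\text{every path from $v$ has a partial run from $a$}\\
\text{all of whose outcomes $(j,u,a')$ satisfy $(u,a',m\cdot j)\in\mathit{Win}$.}
\end{array}
\end{equation}
Since the objective of $\exists$ is a reachability condition, a tree is in $L_N(\aA)$ iff $(\mathrm{root},a_I,m_0)\in\mathit{Win}$.

\begin{theorem}\label{thm:game}
Let $\aA$ be a parity automaton.
\begin{enumerate}[(1)]
\itemsep 0pt
\item For every $N$, the complement of $L_N(\aA)$ is recognized by an eventuality automaton.
\item If $\aB$ is an eventuality automaton and $L(\aB)\cap L(\aA)=\nada$, then $L(\aB)\cap L_N(\aA)=\nada$ for $N=|A||B|+1$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Take fresh letters $x_{a,m}$ for $m\neq\top$, let $\Phi$ be the set of these letters, and read $x_{a,\top}$ as false. Consider the paths that have a partial run from $a$ such that $x_{a',m\cdot j}$ is false at $u$ for every outcome $(j,u,a')$. By Lemma~\ref{lem:local} their descriptions form a regular language: the word automaton guesses the states on the path and remembers the largest priority so far, which determines the permitted states.

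Apply Lemma~\ref{lem:path} to the complement of this language. We get a formula $\psi_{a,m}$ which says that some path has no such partial run. By~\eqref{eq:win}, a tree is outside $L_N(\aA)$ iff the new letters can be interpreted so that the root satisfies
\[
x_{a_I,m_0}\land[\acts^*]\bigwedge_{a\in A,\ m\neq\top}(x_{a,m}\to\psi_{a,m}).
\]
Now use Proposition~\ref{prop:toaut} and closure under projection.

\medskip\noindent
(2) Regard $\aB\times\aA$ as an eventuality automaton with the eventualities of $\aB$, and consider the following auxiliary game on $B\times A$. At $(b,a)$, player $\forall$ chooses $e\in E(b)$. Then $\exists$ chooses a fragment that starts in $(b,a)$ and settles $e$. Finally $\forall$ chooses a frontier node, and the match continues from its label. The round has a priority as in the path game. A stuck player loses, and $\exists$ wins the infinite matches that satisfy the parity condition. A fragment matters only through the set of pairs of a priority and a label that it offers, so this is a finite parity game.

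Suppose that $\exists$ wins from some $(b,a_I)$ with $b\in I$. Apply Lemma~\ref{lem:glue} to her winning region and to the fragments given by a positional winning strategy. We obtain a tree with an accepting run of $\aB$ and a run of $\aA$. An infinite branch leaves every fragment that it enters, so it determines a match guided by her strategy. The run of $\aA$ is therefore accepting as well, a contradiction.

So $\forall$ has a positional strategy $f$ that wins from all these positions. No $f$-guided match from them contains an $N$-burst. Otherwise, two of the rounds with the largest priority of the burst would start at the same position, and $\exists$ would win by repeating the cycle between them.

Now let $\rho$ be an accepting run of $\aB$, from an initial state, on some tree. At a position $(v,a)$ of the path game, $\forall$ takes the eventuality $e$ that $f$ chooses at $(\rho(v),a)$, and plays the path of a complete thread from $(v,e)$. The answer of $\exists$, paired with $\rho$, is a fragment that settles $e$. He chooses the outcome according to $f$. He is never stuck and no $N$-burst appears, so the tree is outside $L_N(\aA)$.
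\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Items (i) and (ii) are equivalent by Proposition~\ref{prop:wcl}. Items (ii) and (iii) are equivalent by Proposition~\ref{prop:toaut} and Theorem~\ref{thm:sep}. Items (iii) and (iv) are equivalent by Theorem~\ref{thm:game}, applied to $\aA$ and to $\aA'$.
\end{proof}

\paragraph{Historical remarks and related results.}
Colcombet and L\"oding~\cite{CL08a} reduced a definability problem on infinite trees to a boundedness problem. Games with a bounded number of challenges are used for weak definability in~\cite{CKLV13,SW16,LQ17}, and go back to~\cite{Rab70}. In the path game a challenge is a single finite path, which is what matches the iteration of \PDL.

\section{Strategies with bounded memory}\label{sec:memory}

A strategy that wins at level $N$ may need memory that grows with $N$, so it cannot be described with a fixed set of labels. In this section we bound the memory, at the price of lowering the level. It is convenient to work with abstract arenas.

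\subsection{Arenas}

An \emph{arena} $\cG$ with priorities $0,\dots,d$ has a set $V$ of positions. Every position has a family of \emph{options}, and every option has a set of \emph{moves} $(j,y)$, where $j$ is a priority and $y\in V$. At each step $\exists$ either \emph{stops} the match or chooses an option, after which $\forall$ chooses one of its moves. If there is no option she has to stop. If there is no move, the match ends with $\forall$ stuck.

A strategy for $\exists$ is \emph{$N$-winning} from $x$ if, among the matches from $x$ that it guides,
\begin{itemize}
\itemsep 0pt
\item every infinite match satisfies the parity condition, and
\item every match that she stops contains an $N$-burst.
\end{itemize}
We write $W_N(\cG)$ for the set of positions from which she has such a strategy. Both conditions are preserved if a finite prefix is added to a match. So a match meets them whenever $\exists$ eventually follows one strategy, begun at a position from which it is $N$-winning.

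We derive new arenas from $\cG$ by keeping some options and deleting some of their moves. A strategy for a derived arena can be followed in $\cG$ until $\forall$ plays a deleted move.

\begin{lemma}\label{lem:split}
From every position in $W_{n+m}(\cG)$, player $\exists$ has an $m$-winning strategy whose matches stay in $W_n(\cG)$.
\end{lemma}
\begin{proof}
She follows an $(n+m)$-winning strategy and stops at the first $m$-burst. The match so far never contains an $(m+1)$-burst. Hence any continuation that completes an $(n+m)$-burst contains an $n$-burst, and the rest of the original strategy is $n$-winning.
\end{proof}

Suppose that $d$ is odd. For $X\subseteq V$, let $\cG[X]$ keep the options whose moves of priority $d$ all lead into $X$, and delete these moves. Put $O_n(X):=W_n(\cG[X])$. This set is monotone in $X$. For a sequence of sets indexed by ordinals we write $X_{<\beta}:=\bigcup_{\gamma<\beta}X_\gamma$.

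\begin{lemma}\label{lem:odd}
Let $d$ be odd and define $X_\beta:=O_{n+m}(X_{<\beta})$.
\begin{enumerate}[(1)]
\itemsep 0pt
\item Every position of $W_{n+m}(\cG)$ belongs to some $X_\beta$.
\item From $X_\beta$, player $\exists$ has an $m$-winning strategy in $\cG$ whose matches stay in $O_n(X_{<\beta})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The union $X$ of the $X_\beta$ satisfies $X=O_{n+m}(X)$. Take an $(n+m)$-winning strategy that stops at the first $(n+m)$-burst. Consider its partial matches that are empty or end with priority $d$. By the parity condition they contain no infinite increasing chain, so we can prove by well-founded induction that they all end in $X$. Such a match contains no $(n+m)$-burst, and no burst contains the priority $d$. The rest of the strategy is therefore still $(n+m)$-winning. By induction its next moves of priority $d$ lead into $X$. So the current position is in $O_{n+m}(X)$.

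(2) Use Lemma~\ref{lem:split} in $\cG[X_{<\beta}]$. A move of priority $d$ leads into some $X_\gamma$ with $\gamma<\beta$, and she starts again with $\gamma$. This happens finitely often, and $O_n(X_{<\gamma})\subseteq O_n(X_{<\beta})$.
\end{proof}

\subsection{Pruning}

If $\exists$ changes her strategy in the middle of a burst, she may have no way to complete another one. We remove this danger by restricting her options. A \emph{pruning} $\cP$ of $\cG$ keeps all positions and some of the options, with all their moves. A \emph{dead end} is a position without options. We write $\cP^+$ for the arena in which every dead end of $\cP$ receives an option with no moves, so that reaching it is a win for $\exists$.

\begin{lemma}\label{lem:prune}
For all $d$ and $N$ there is $N'$ such that every arena $\cG$ with priorities $0,\dots,d$ has a pruning $\cP$ with the following properties.
\begin{description}
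\itemsep 0pt
\item[(safety)] Every match of $\cP$ from $W_{N'}(\cG)$ to a dead end contains an $N$-burst.
\item[(liveness)] Every position belongs to $W_N(\cP^+)$.
\end{description}
\end{lemma}
\begin{proof}
We use induction on $d$. If $d=0$ there are no bursts. Take $N'=1$ and keep the options whose moves all lead into $W_1(\cG)$. Every position of $W_1(\cG)$ has such an option, which gives safety. For liveness, she never stops.

\medskip\noindent
\emph{Case $d$ odd.} Let $n$ be given by the induction hypothesis for $d-1$ and $N$, and put $N':=n+N$. Let $X$ be the union of the sets $X_\beta$ of Lemma~\ref{lem:odd}, with $m=N$, and let $H:=O_n(X)$. By that lemma, $W_{N'}(\cG)\subseteq X\subseteq H$, and from $X$ she has an $N$-winning strategy that stays in $H$.

Let $\cP'$ be the pruning of $\cG[X]$ given by the induction hypothesis. It is safe from $H$, so it has no dead end in $H$. Let $\cP$ keep the options of $\cP'$, and also those options at positions of $H$ whose moves all lead into $H$. The two prunings have the same dead ends.

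For safety, take a match from $H$ to a dead end and consider its part from the last visit to $H$. This part uses only options of $\cP'$. It has no move of priority $d$, since such a move leads into $X\subseteq H$. It is thus a match of $\cP'$, and contains an $N$-burst.

For liveness, she follows an $N$-winning strategy for $(\cP')^+$. If priority $d$ occurs, the match is in $X$ and she changes to the strategy that stays in $H$.

\medskip\noindent
\emph{Case $d$ even and positive.} Let $n$ be given by the induction hypothesis for $d-1$ and $2N$, and put $N':=Nn$. Let $V_0:=V$ and $V_i:=W_{in}(\cG)$ for $1\leq i\leq N$. Let $\cG_i$ have the positions $V_{i-1}$ and the options whose moves all lead into $V_{i-1}$, with the moves of priority $d$ deleted. Then $V_i\subseteq W_n(\cG_i)$. This is immediate for $i=1$ and follows from Lemma~\ref{lem:split} otherwise.

Let $\cP_i$ be the pruning of $\cG_i$ given by the induction hypothesis. Let $K_i$ be the set of positions reached from $V_i$ by a match of $\cP_i$ without an $N$-burst, and put $K_{N+1}:=\nada$. Then $V_i\subseteq K_i\subseteq V_{i-1}$, so $K_N\subseteq\dots\subseteq K_1$. As $\cP_i$ is safe for $2N$,
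\begin{equation}\label{eq:core}
\text{every match of $\cP_i$ from $K_i$ to a dead end of $\cP_i$ contains an $N$-burst.}
\end{equation}
Let $\cP$ keep, for each $i$, the options of $\cP_i$ at positions in $K_1\setminus K_{i+1}$. By~\eqref{eq:core}, its dead ends are exactly the positions outside $K_1$.

For safety, take a match from $V_N$ to a dead end. For each $i$, consider the segment from the last visit to $V_i$ up to the next position outside $K_i$. Its options are chosen at positions of $K_i$, so they come from some $\cP_h$ with $h\geq i$. An option with $h>i$ would lead back into $V_{h-1}\subseteq V_i$. Hence they all come from $\cP_i$. By the definition of $K_i$, the segment contains an $N$-burst or the priority $d$. It ends in $V_{i-1}$, so the $N$ segments have no moves in common. Either one of them contains an $N$-burst, or $d$ occurs $N$ times, which is again an $N$-burst.

For liveness, from a position in $K_i\setminus K_{i+1}$ she follows a $2N$-winning strategy for $\cP_i^+$ and stops at the first $N$-burst. By~\eqref{eq:core} she meets no dead end of $\cP_i$ before that. If the match leaves $K_1$, she wins at once. If it enters $K_{i+1}$, or if priority $d$ occurs, she starts again from the current position. A restart without priority $d$ increases $i$. So a match with infinitely many restarts contains $d$ infinitely often, and satisfies the parity condition.
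\end{proof}

\subsection{Tree arenas}

An arena is a \emph{tree arena of width $w$} if its positions are distributed over the nodes of a tree, with at most $w$ at each node, and every move goes from a node to one of its children. A strategy has \emph{memory $M$} if it keeps a value from $M$, initialized according to the first position. Its choices depend only on the position and this value. The value is updated according to these and the move played.

\begin{proposition}\label{prop:memory}
For all $d$, $w$ and $N$ there is $N'$ with the following property. In every tree arena $\cG$ of width $w$ with priorities $0,\dots,d$, player $\exists$ has a strategy with memory of size $4^{d+w}$ that is $N$-winning from all of $W_{N'}(\cG)$.
\end{proposition}
\begin{proof}
We use induction on $d+w$. The case $w=0$ is vacuous. If $d=0$, she needs no memory to stay in $W_1(\cG)$.

Otherwise, it is enough to find $r\geq N$ for which the conclusion holds in all arenas with $W_r(\cG)=V$. Indeed, apply Lemma~\ref{lem:prune} with $d$ and $r$ to obtain $N'$ and $\cP$. By liveness, $\cP^+$ is such an arena. She uses its strategy in $\cG$ and stops at the dead ends of $\cP$, which is allowed by safety.

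If $d$ is even, take $r\geq N$ large enough for $d-1$ and $w$. She uses the strategy for the arena with the moves of priority $d$ deleted, and restarts it after each such move. A match with infinitely many restarts satisfies the parity condition.

Let $d$ be odd. Choose $n\geq N$ large enough for both $(d-1,w)$ and $(d,w-1)$. Put $r:=3n$, assume $W_r(\cG)=V$, and define
\[
X_\beta:=O_{3n}(X_{<\beta}),\qquad Y_\beta:=O_{2n}(X_{<\beta}),\qquad Z_\beta:=O_n(X_{<\beta}).
\]
These sets grow with $\beta$ and satisfy $X_\beta\subseteq Y_\beta\subseteq Z_\beta$. By Lemma~\ref{lem:odd}(1), every position lies in some $X_\beta$. For a finite set $S$ of positions, let $\mathrm{rk}(S)$ be the least $\gamma$ with $S\subseteq Y_\gamma$. If $S\neq\nada$, then $S\not\subseteq Y_{<\mathrm{rk}(S)}$.

\medskip\noindent
\emph{Ranks of nodes.} Write $V(v)$ for the set of positions at a node $v$. We define an ordinal $\beta(v)$ from the root downwards. Put $S:=V(v)\cap Z_{\beta(u)}$ if $v$ has a parent $u$, and $S:=\nada$ if $v$ is the root.
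\begin{itemize}
\itemsep 0pt
\item If $S=\nada$, then $v$ is a \emph{reset}, and $\beta(v):=\mathrm{rk}(V(v))$.
\item If $S\neq\nada$ and $\mathrm{rk}(S)<\beta(u)$, then $v$ is a \emph{drop}, and $\beta(v):=\mathrm{rk}(S)$.
\item Otherwise $\beta(v):=\beta(u)$.
\end{itemize}
A move is \emph{crossing} if it leads to a reset or a drop. Define sets $X^-\subseteq Y^-\subseteq Y\subseteq Z$ by putting a position at $v$ in them iff it belongs to $X_{<\beta(v)}$, $Y_{<\beta(v)}$, $Y_{\beta(v)}$ and $Z_{\beta(v)}$, respectively. Then
\begin{equation}\label{eq:width}
\text{every non-empty $V(v)$ contains a position of $Z\setminus Y^-$.}
\end{equation}
At a reset this holds because $V(v)\subseteq Y$ and $V(v)\not\subseteq Y^-$. At any other node it holds because $S\subseteq Z$ and $\mathrm{rk}(S)\geq\beta(v)$.

\medskip\noindent
\emph{Four smaller arenas.} The table below defines arenas $\cG_1,\dots,\cG_4$. In it, $\beta$ stands for $\beta(v)$, where $v$ is the node of the current position, and a $d$-move is a move of priority $d$.
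\begin{center}\small
\begin{tabular}{|c|c|l|l|c|}\hline
&Positions&Options kept&Moves deleted&Start in\\\hline
$\cG_1$&$V$&all moves into $Z_\beta$, $d$-moves into $X_{<\beta}$&crossing moves, $d$-moves&$Y$\\
$\cG_2$&$Y^-$&all moves into $Y_{<\beta}$&crossing moves&$X^-$\\
$\cG_3$&$V$&$d$-moves into $X_{<\beta}$&crossing moves, $d$-moves&$Z$\\
$\cG_4$&$V\setminus Z$&all options&moves into $Z$&$V\setminus Z$\\\hline
\end{tabular}
\end{center}
In each row, the last set is contained in $W_n(\cG_i)$. To see this, note that $\beta$ is constant along the matches of the first three arenas. For $\cG_1$ use Lemma~\ref{lem:split} in $\cG[X_{<\beta}]$, together with $X_{<\beta}\subseteq Z_\beta$. For $\cG_2$ use Lemma~\ref{lem:odd}(2), which gives from $X_\gamma$ an $n$-winning strategy that stays in $Y_\gamma$. For $\cG_3$ use the definition of $Z_\beta$, and for $\cG_4$ use $W_r(\cG)=V$.

The arenas $\cG_1$ and $\cG_3$ do not use the priority $d$. By~\eqref{eq:width}, the arenas $\cG_2$ and $\cG_4$ have width $w-1$. The induction hypothesis gives strategies $f_1,\dots,f_4$, each with memory of size $4^{d+w-1}$, that are $N$-winning from the sets in the last column.

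\medskip\noindent
\emph{The combined strategy.} To \emph{start} at a position, she begins $f_1$ if it is in $Y$, $f_3$ if it is in $Z\setminus Y$, and $f_4$ otherwise. She follows her current strategy until $\forall$ plays a deleted move. If she was following $f_1$ or $f_3$ and the move is not crossing, then it leads into $X^-$, and she begins $f_2$. After any other deleted move she starts at the new position. The memory is the disjoint union of the four memories.

She only stops when some $f_i$ stops, hence after an $N$-burst. It remains to show that she changes strategy finitely often in an infinite match.

Say that she is \emph{committed} while she follows $f_1$ or $f_2$. Suppose that a crossing move from a node $u$ to a node $v$ is played while she is committed. The new position is in $Z_{\beta(u)}$, so it belongs to the set $S$ used to define $\beta(v)$. Hence $v$ is a drop, the position is in $Y$, and she begins $f_1$. So, once committed, she stays committed and the match reaches no further reset. On the other hand, she becomes committed at any reset, since all positions there are in $Y$.

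A match therefore visits at most one reset. Apart from this visit, $\beta$ never increases, and it decreases at every drop. So there are finitely many crossing moves. After the last one, her strategy can only change from $f_4$ to $f_1$ or $f_3$, and from these to $f_2$.
\end{proof}

\paragraph{Historical remarks and related results.}
The idea of trading the bound on counters for memory is due to Colcombet and L\"oding. For the player who wants to keep the counters \emph{small}, such a trade-off fails on general arenas and holds on thin trees~\cite{FHKS15}. Vanden Boom~\cite{VB11} obtained one for B\"uchi conditions. Proposition~\ref{prop:memory} concerns the other player, with counters that are tied to the priorities. The induction on the width is reminiscent of the rank construction of Kupferman and Vardi~\cite{KV01}.

\section{Deciding definability}\label{sec:decide}

In this section we prove the following theorem, and then derive the main results from it.

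\begin{theorem}\label{thm:bounded}
Given an \MSO-definable tree language $L$ and a parity automaton $\aA$, it is decidable whether $L\cap L_N(\aA)=\nada$ for some $N$.
\end{theorem}

\subsection{From the path game to a tree arena}

We let $\forall$ reveal his path one edge at a time, while $\exists$ keeps a set of candidate runs. The arena $\cS(\aA,\tT)$ has the positions $(v,S)$, where $v$ is a node of $\tT$ and $\nada\neq S\subseteq A\times\{1,\dots,d\}$. A pair $(a,j)\in S$ stands for a run that reaches $v$ in state $a$ and whose largest priority in the current round is $j$. We write $[a]:=\{(a,\Omega(a))\}$.

A \emph{candidate} at $(v,S)$ is a triple $(a,j,\rho)$, where $(a,j)\in S$ and $\rho$ is a labelling of the children of $v$ that is correct with $a$ at $v$. An option at $(v,S)$ assigns to every child $u$ two subsets $C_u$ and $S_u\neq\nada$ of $A\times\{1,\dots,d\}$. Say that a candidate is \emph{covered} at $u$ if $(\rho(u),j)\in C_u$. We require:
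\begin{enumerate}[label=(O\arabic*)]
\itemsep 0pt
\item Some candidate is covered at all children.
\item For each child $u$, every member of $S_u$ has the form $(\rho(u),\max\{j,\Omega(\rho(u))\})$ for a candidate $(a,j,\rho)$ that is covered at all children other than $u$.
\end{enumerate}
The moves of the option are $(0,(u,S_u))$ for every child $u$, and $(j,(u,[a']))$ for every $(a',j)\in C_u$. This is a tree arena of width $2^{d|A|}$.

\begin{lemma}\label{lem:step}
$\tT\in L_N(\aA)$ iff $(\mathrm{root},[a_I])\in W_N(\cS(\aA,\tT))$.
\end{lemma}
\begin{proof}
Identify a move $(j,(u,[a']))$ of positive priority with the triple $(j,u,a')$.
\begin{claim}
For a node $v$, a state $a$ and a set $U$ of triples, the following are equivalent:
\begin{enumerate}[(a)]
\itemsep 0pt
\item Every path from $v$ has a partial run from $a$ with all outcomes in $U$.
\item From $(v,[a])$, player $\exists$ can play without stopping until the first move of positive priority, and ensure that this move, if there is one, is in $U$.
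\end{enumerate}
\end{claim}
\begin{pfclaim}
\fbox{$\Rightarrow$} She takes $C_u:=\{(a',j)\mid(j,u,a')\in U\}$ and the largest sets $S_u$ allowed by (O2). Suppose that $\forall$ follows $v=v_0,\dots,v_n$ with priority $0$. Consider the labellings of this path and of the children of $v_0,\dots,v_{n-1}$ that start in $a$, are correct at $v_0,\dots,v_{n-1}$, and have their outcomes in $U$. By induction on $n$, the current set $S$ records, for each of them, the state at $v_n$ and the largest priority on the path. Hence (a) for this path gives (O1), and (a) for its extension by a child $u$ gives $S_u\neq\nada$.

\noindent
\fbox{$\Leftarrow$} Let $\forall$ follow the given path with priority $0$. Choose a candidate at its last node by (O1), and trace it back to $v$ by (O2). This gives a partial run from $a$. Each of its outcomes was a move available to $\forall$, so it belongs to $U$.
\end{pfclaim}

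Suppose that $(\mathrm{root},a_I,m_0)\in\mathit{Win}$. By~\eqref{eq:win} and the Claim, $\exists$ can make every move of positive priority lead to an earlier stage of the least fixpoint. She stops when $\top$ is reached. In an infinite match almost all priorities are $0$, so this strategy is $N$-winning.

Suppose that the triple is not in $\mathit{Win}$, and let $\exists$ use any strategy that only stops after an $N$-burst. By~\eqref{eq:win} and the Claim, some match reaches, with its first move of positive priority, another triple outside $\mathit{Win}$. Repeating this gives a match with infinitely many positive priorities and no $N$-burst. Such a match violates the parity condition.
\end{proof}

\subsection{Bounding the bursts of traces}

Fix a finite set $Q$ and $\iota\in Q$. Consider trees in which the color of every node $v$ determines a relation $R(v)\subseteq Q\times\{0,\dots,d\}\times Q$ and a set $H(v)\subseteq Q$. A \emph{trace} along a finite or infinite sequence $v_0,v_1,\dots$ of successive nodes from the root is a sequence of triples $(q_{i-1},j_i,q_i)\in R(v_i)$ with $q_{-1}=\iota$. It \emph{halts} if it is finite and ends with $q_n\in H(v_n)$.

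The next proof adapts Boja\'nczyk's limitedness game~\cite{Boj15} to trees. The scores come from Colcombet and L\"oding~\cite{CL08b}.

\begin{lemma}\label{lem:trace}
Given an \MSO-definable class $\mathcal K$ of such trees, it is decidable whether there is $N$ such that every tree in $\mathcal K$ has a halting trace without an $N$-burst.
\end{lemma}
\begin{proof}
Take a parity automaton for $\mathcal K$ and play the following game from its initial state. At a state $a$, player $\exists$ chooses a color $c$, with its relation $R$ and set $H$, and a function $\tau\in\Delta(a,c)$. Then $\forall$ selects a subset of $R$. A trace is \emph{selected} if it uses only selected triples. If a selected trace halts in this round, $\forall$ wins. Otherwise he chooses $(\ell,a')$ with $\tau(\ell,a')>0$, and the match continues from $a'$. A stuck player loses. Player $\forall$ wins an infinite match iff
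\begin{enumerate}[(i)]
\itemsep 0pt
\item the sequence of states violates the parity condition, and
\item on no infinite selected trace is the largest recurring priority even and positive.
\end{enumerate}
Store the endpoints of the selected traces in the position. This makes it an $\omega$-regular game on a finite graph. By Fact~\ref{fact:games}, it is enough to show that $N$ exists iff $\forall$ wins.

\medskip\noindent
\fbox{$\Leftarrow$} Take a finite-memory winning strategy for $\forall$. Let $s$ be the number of pairs of a position and a memory value, and put $N:=s|Q|+1$. No selected trace contains an $N$-burst. Otherwise, two rounds with the largest priority of the burst would begin with the same position, memory value and element of the trace. By repeating the cycle between them, $\exists$ would make (ii) fail.

Given a tree in $\mathcal K$, let $\exists$ read her moves from an accepting run, always going to a child with the action and state chosen by $\forall$. She is never stuck and (i) cannot hold. So a selected trace halts, and it has no $N$-burst.

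\medskip\noindent
\fbox{$\Rightarrow$} Suppose that $\exists$ wins, and let $N\geq2$. Define monotone maps on the natural numbers by
\[
g_0(x):=x,\qquad g_{2i+1}(x):=\lfloor x/N^i\rfloor N^i,\qquad g_{2i+2}(x):=(\lfloor x/N^i\rfloor+1)N^i\qquad(i\geq0).
\]
The \emph{score} of a finite trace is obtained by applying the maps of its priorities to $0$, in order. If the trace has no $N$-burst, then the digit of weight $N^i$ in its score counts the occurrences of $2i+2$ since the last larger priority. The score is then below $C:=N^{\lfloor d/2\rfloor}$. If the largest recurring priority of an infinite trace is $2i+2$, then $\lfloor x/N^i\rfloor$ eventually never decreases, and it increases infinitely often. The scores of its prefixes are then unbounded.

Let $\forall$ keep a partial function $\sigma$ on $Q$, which at first is only defined by $\sigma(\iota)=0$. In each round, the new value at $q'$ is
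\[
\min\{g_j(\sigma(q))\mid(q,j,q')\in R\text{ and $\sigma(q)$ is defined}\},
\]
provided that this minimum exists and is below $C$. He selects the triples that attain these values. Every selected trace has a score below $C$, so (ii) holds. By monotonicity, $\sigma$ is defined at the endpoint of every trace without an $N$-burst, so a selected trace has the same endpoint.

Unfold the winning strategy of $\exists$ against these selections into a tree, in which a node with transition $\tau$ has $\tau(\ell,a')$ many $\ell$-children with state $a'$. As she wins and (ii) holds, every infinite branch satisfies the parity condition. So the tree is in $\mathcal K$. No selected trace halts, and hence every halting trace has an $N$-burst. As $N$ was arbitrary, there is no bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $w:=2^{d|A|}$ and let $M$ be a set of size $4^{d+w}$. Let $Q$ consist of $\iota$ and the pairs $(S,\mu)$, where $S$ is as in $\cS(\aA,\tT)$ and $\mu\in M$. A strategy with memory $M$ in $\cS(\aA,\tT)$ is described by the following labels on $\tT$.
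\begin{itemize}
\itemsep 0pt
\item $H(v)$ is the set of pairs $(S,\mu)$ with which the strategy stops at $v$.
\item For a child $u$ of $v$, the relation $R(u)$ contains $((S,\mu),j,(S',\mu'))$ iff the option chosen at $(v,S)$ with memory $\mu$ has the move $(j,(u,S'))$, and this move updates the memory to $\mu'$.
\item $R(\mathrm{root})=\{(\iota,0,([a_I],\mu_0))\}$, where $\mu_0$ is the initial memory value.
\end{itemize}
Apart from their first step, the traces are the matches guided by the strategy. The halting traces are the matches that it stops.

Let $\mathcal K$ be the class of labelled trees such that the underlying tree is in $L$, the labels describe a strategy, and all infinite traces satisfy the parity condition. This class is effectively definable in \MSO. Indeed, the sets $C_u$ and $S_u$ of an option can be read from $R(u)$, conditions (O1) and (O2) quantify over labellings of the children by a finite set, and an infinite trace is a labelling of a branch by a finite set.

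By Lemma~\ref{lem:step} and Proposition~\ref{prop:memory}, the language $L$ meets every $L_N(\aA)$ iff, for every $N$, some tree in $\mathcal K$ has an $N$-burst on each halting trace. This is decidable by Lemma~\ref{lem:trace}.
\end{proof}

\subsection{Definability in WCL and in PDL}

\begin{proof}[Proof of Theorem~\ref{thm:wcl}]
Let $L$ be the language of the given formula. Compute parity automata $\aA$ and $\aA'$ for $L$ and its complement. Apply Theorem~\ref{thm:bounded} to $L$ and $\aA'$, and to the complement of $L$ and $\aA$. As the approximations decrease with $N$, both answers are positive iff condition (iv) of Theorem~\ref{thm:char} holds. In that case a defining formula, in \WCL{} or in \GPDL, can be found by enumeration, since equivalence on trees is decidable.

Labellings of the infinite binary tree are the trees over two actions in which every node has exactly one child for each action. This class is definable in \WCL. So a language is definable relative to this class iff its intersection with the class is definable.
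\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pdl}]
Let $\varphi\in\muML$. We can work over a fixed finite vocabulary containing that of $\varphi$, since any other letter or action in an equivalent formula can be replaced by $\bot$ or $\bot?$. We show that $\varphi$ is equivalent to a \PDL{} formula iff its tree models are definable in \GPDL. The latter is decidable by Theorem~\ref{thm:wcl} and Proposition~\ref{prop:wcl}.

One direction is immediate. For the other, let $\theta\in\GPDL$ agree with $\varphi$ on trees. Obtain $\theta^\bullet\in\PDL$ by replacing every $\dia{\ell}^{\geq k}$ by $\dia{\ell}$. In an $\omega$-unravelling every child has infinitely many isomorphic copies, so $\theta$ and $\theta^\bullet$ agree there. For every transition system $\mS$,
\begin{align*}
\mS\models\varphi&\quad\text{iff}\quad\mS^\omega\models\varphi\tag{bisimulation invariance}\\
&\quad\text{iff}\quad\mS^\omega\models\theta\tag{$\mS^\omega$ is a tree}\\
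&\quad\text{iff}\quad\mS^\omega\models\theta^\bullet\\
&\quad\text{iff}\quad\mS\models\theta^\bullet.\tag{bisimulation invariance}
\end{align*}
Finally, \muML{} has the finite model property~\cite{Koz88}. So a \PDL{} formula agrees with $\varphi$ on all finite systems iff it agrees with $\varphi$ on all systems.
\end{proof}

\begin{corollary}
It is decidable whether a formula of \MSO{} is equivalent on trees to a formula of \PDL.
\end{corollary}
\begin{proof}
Decide whether there is an equivalent $\theta\in\GPDL$. If there is, compute it and test whether $\theta$ and $\theta^\bullet$ agree on trees. By the previous proof they do whenever $\theta$ has a \PDL{} equivalent.
\end{proof}

\section{Conclusions and open problems}

We have obtained the following results.
\begin{enumerate}
\itemsep 0pt
\item Definability in \PDL{} is decidable for the modal $\mu$-calculus, over all and over finite transition systems (Theorem~\ref{thm:pdl}).
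\item Definability in \WCL{} is decidable for \MSO, on all trees and on the infinite binary tree (Theorem~\ref{thm:wcl}).
\item Definability in \WCL{} is characterized by eventuality automata and by the path game (Theorem~\ref{thm:char}).
\end{enumerate}
The method does not apply to definability relative to the class of finite trees. Lemma~\ref{lem:glue} builds infinite trees, so the separation theorem needs the two languages to be disjoint on those as well.

\paragraph{Open questions.}
\begin{itemize}
\item \textit{Complexity}: We have not tried to optimize the procedure. What is the complexity of \PDL-definability, and how large must the \PDL{} formula be?
\item \textit{Test-free \PDL}: The separating formulas of Theorem~\ref{thm:sep} use tests, and test-free \PDL{} does not have interpolation~\cite{Gat26}. Is definability in this fragment decidable?
\item \textit{Converse}: Is it decidable whether a formula of the two-way $\mu$-calculus is equivalent to a formula of \PDL{} with converse?
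\end{itemize}

\begin{thebibliography}{CKLV13}
\small\itemsep 0pt

\bibitem[BGH$^+$26]{BGH26} M.~Borzechowski, M.~Gattinger, H.~H. Hansen, R.~Ramanayake, F.~Trucco Dalmas and Y.~Venema. Propositional Dynamic Logic has Craig interpolation: a tableau-based proof. \emph{Logical Methods in Computer Science} 22(4), 2026. arXiv:2503.13276.

\bibitem[BL69]{BL69} J.~R. B\"uchi and L.~H. Landweber. Solving sequential conditions by finite-state strategies. \emph{Transactions of the AMS} 138:295--311, 1969.

\bibitem[BM17]{BM17} M.~Boja\'nczyk and H.~Michalewski. Some connections between universal algebra and logics for trees. arXiv:1703.04736, 2017.

\bibitem[Boj04]{Boj04} M.~Boja\'nczyk. \emph{Decidable Properties of Tree Languages}. PhD thesis, University of Warsaw, 2004.

\bibitem[Boj15]{Boj15} M.~Boja\'nczyk. Star height via games. In \emph{LICS}, 2015. arXiv:1708.03603.

\bibitem[Car15a]{Car15a} F.~Carreiro. Characterization theorems for PDL and FO(TC). arXiv:1501.02607, 2015.

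\bibitem[Car15b]{Car15b} F.~Carreiro. PDL is the bisimulation-invariant fragment of weak chain logic. In \emph{LICS}, 2015.

\bibitem[CKLV13]{CKLV13} T.~Colcombet, D.~Kuperberg, C.~L\"oding and M.~Vanden Boom. Deciding the weak definability of B\"uchi definable tree languages. In \emph{CSL}, 2013.

\bibitem[CL08a]{CL08a} T.~Colcombet and C.~L\"oding. The non-deterministic Mostowski hierarchy and distance-parity automata. In \emph{ICALP}, 2008.

\bibitem[CL08b]{CL08b} T.~Colcombet and C.~L\"oding. The nesting-depth of disjunctive $\mu$-calculus for tree languages and the limitedness problem. In \emph{CSL}, 2008.

\bibitem[CV14]{CV14} F.~Carreiro and Y.~Venema. PDL inside the $\mu$-calculus: a syntactic and an automata-theoretic characterization. In \emph{Advances in Modal Logic} 10, 2014.

\bibitem[EJ91]{EJ91} E.~A. Emerson and C.~S. Jutla. Tree automata, mu-calculus and determinacy. In \emph{FOCS}, 1991.

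\bibitem[FHKS15]{FHKS15} N.~Fijalkow, F.~Horn, D.~Kuperberg and M.~Skrzypczak. Trading bounds for memory in games with counters. In \emph{ICALP}, 2015. arXiv:1709.03121.

\bibitem[FL79]{FL79} M.~J. Fischer and R.~E. Ladner. Propositional dynamic logic of regular programs. \emph{Journal of Computer and System Sciences} 18(2):194--211, 1979.

\bibitem[Gat26]{Gat26} M.~Gattinger. Propositional Dynamic Logic without tests does not have Craig interpolation. arXiv:2611.16759, 2026.

\bibitem[JK25]{JK25} J.~C. Jung and J.~Ko{\l}odziejski. The complexity of defining and separating fixpoint formulae in modal logic. arXiv:2509.24583, 2025.

\bibitem[Koz88]{Koz88} D.~Kozen. A finite model theorem for the propositional $\mu$-calculus. \emph{Studia Logica} 47(3):233--241, 1988.

\bibitem[KV01]{KV01} O.~Kupferman and M.~Y. Vardi. Weak alternating automata are not that weak. \emph{ACM Transactions on Computational Logic} 2(3):408--429, 2001.

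\bibitem[KW02]{KW02} R.~K\"usters and T.~Wilke. Deciding the first level of the $\mu$-calculus alternation hierarchy. In \emph{FSTTCS}, 2002.

\bibitem[LQ17]{LQ17} K.~Lehtinen and S.~Quickert. $\Sigma^\mu_2$ is decidable for $\Pi^\mu_2$. arXiv:1703.03239, 2017.

\bibitem[MR03]{MR03} F.~Moller and A.~Rabinovich. Counting on CTL$^*$: on the expressive power of monadic path logic. \emph{Information and Computation} 184(1):147--159, 2003.

\bibitem[Ott99]{Ott99} M.~Otto. Eliminating recursion in the $\mu$-calculus. In \emph{STACS}, 1999.

\bibitem[Pra79]{Pra79} V.~R. Pratt. Models of program logics. In \emph{FOCS}, 1979.

\bibitem[Rab70]{Rab70} M.~O. Rabin. Weakly definable relations and special automata. In \emph{Mathematical Logic and Foundations of Set Theory}, North-Holland, 1970.

\bibitem[SW16]{SW16} M.~Skrzypczak and I.~Walukiewicz. Deciding the topological complexity of B\"uchi languages. In \emph{ICALP}, 2016.

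\bibitem[Tho84]{Tho84} W.~Thomas. Logical aspects in the study of tree languages. In \emph{CAAP}, 1984.

\bibitem[Tho87]{Tho87} W.~Thomas. On chain logic, path logic, and first-order logic over infinite trees. In \emph{LICS}, 1987.

\bibitem[VB11]{VB11} M.~Vanden Boom. Weak cost monadic logic over infinite trees. In \emph{MFCS}, 2011.

\bibitem[Wal02]{Wal02} I.~Walukiewicz. Monadic second-order logic on tree-like structures. \emph{Theoretical Computer Science} 275:311--346, 2002.

\end{thebibliography}
\end{document}
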